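\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Mi}{M_{\infty}}
\newcommand{\ben}{\begin{enumerate}}
\newcommand{\een}{\end{enumerate}}
\newcommand{\pf}{\noindent {\bf Proof:} }
\newcommand{\step}[1]{\medskip\noindent {\bf \##1:}}
\newcommand{\para}{\medskip\noindent}

\begin{document}
\title{On taut foliations for some cyclic branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Let $K$ be a knot in $S^{3}$, or the connected binding of an open book for a closed, oriented three-manifold. Write $\Delta$ for its Alexander polynomial and $Y_{n}$ for its $n$-fold cyclic branched cover. For an open book with page $F$ and monodromy $\phi$, this means that $\Delta$ is the characteristic polynomial of $\phi$ on $H_{1}(F)$, and that $Y_{n}$ is the open book with monodromy $\phi^{n}$.

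\para In \cite{Robe}, L. Roberts studied the monodromies which twist along every curve of a linear chain, with signs alternating along the chain, and showed that their open books are $L$-spaces. This class is closed under taking powers, so every $Y_{n}$ is an $L$-space. More knots with this property appear in \cite{Pete} and \cite{Issa}. Our purpose is to go in the other direction, and find out what the property forces.

\begin{thm}\label{thm:main}
If the Alexander polynomial of a knot in $S^{3}$ has a root on the unit circle, then infinitely many of its cyclic branched covers are not $L$-spaces.
\end{thm}

\noindent In particular, a knot whose cyclic branched covers are all $L$-spaces has vanishing Tristram--Levine signature function. A manifold with a co-oriented taut foliation is not an $L$-space, \cite{Genu}, \cite{Kaze}, \cite{Bowd}, and we will deduce Theorem \ref{thm:main} from

\begin{thm}\label{thm:fol}
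Let $K$ be a hyperbolic knot in $S^{3}$, or the connected binding of an open book with pseudo-Anosov monodromy. If $\Delta$ has a root $\al$ on the unit circle, then infinitely many $Y_{n}$ have co-oriented taut foliations. If no root of $\Delta$ is a root of unity, this holds for all but finitely many denominators $n$ of the continued fraction convergents of $\arg(\al)/2\pi$.
\end{thm}

\noindent Thus a pseudo-Anosov monodromy can behave as in \cite{Robe} only if its action on homology is hyperbolic.

\para Earlier results of this kind need some positivity. M. Boileau, S. Boyer and C. Gordon treat strongly quasipositive knots, \cite{BBG}. M. Hedden and T. Mark, \cite{Hedd}, and S. Boyer and Y. Hu, \cite{BoHu}, treat fibered knots with non-zero fractional Dehn twist coefficient. Prime satellite knots are settled in \cite{BGH}. Without positivity one has results on orderability: for example, the large cyclic branched covers of a two-bridge knot with non-zero signature have left-orderable groups, \cite{YiHu}, \cite{Gord}. The $L$-space conjecture predicts that these are not $L$-spaces. We confirm this for infinitely many $n$. We expect the conclusion of Theorem \ref{thm:fol} to hold for all large $n$, but we do not prove that.

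\para The root $\al$ gives a bounded $2$-cycle in the infinite cyclic cover. When $\al^{n}$ is close to $1$ it nearly closes up in $Y_{n}$, and we obtain a surface with a great many sheets and comparatively little boundary, lying on a link. In section 3 we show that if this link lies inside a thick stack of parallel sheets with genus, then either the boundary can be absorbed into the holonomy of a taut foliation or the surface can be simplified by a definite amount. This uses D. Gabai's sutured manifolds, \cite{Gab1}, and the familiar device of cancelling holonomy with a commutator, as in \cite{TaoL}. In section 4 we choose the link and the surface to be as simple as possible. In section 5 we find thick stacks in this surface by passing to a stationary limit, in the manner of Benjamini and Schramm. In section 6 we move the boundary into them at negligible cost. Examples follow in the last section.

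\section{Background on Alexander polynomials}

\noindent Until the proof of Theorem \ref{thm:fol} is complete, $K$ and $\al$ are as in that theorem, no root of $\Delta$ is a root of unity, and $n$ tends to infinity through denominators of convergents. Thus
\begin{equation}\label{eq:dio}
|1-\al^{n}| \leq 2\pi/n, \qquad \mbox{and} \qquad |1+\al^{q}| \leq 4\pi/n \ \mbox{ for some } 0 \leq q < n.
\end{equation}

\noindent Let $M$ be the exterior of $K$, and let $F$ be the page or a minimal genus Seifert surface. Let $M_{n}$ and $\Mi$ be the cyclic covers, $\tau$ the deck transformation, and $F_{k}=\tau^{k}F_{0}$ the lifts of $F$. We write $M[i,j]$ for the part between $F_{i}$ and $F_{j}$, and call $M[j,j+1]$ {\em level} $j$. A compact part of $\Mi$ will be identified with its image in $M_{n}$.

\para The space $H=H_{1}(\Mi;\Q)$ is finite dimensional, and the eigenvalues of $\tau$ on it are the roots of $\Delta$. So $\tau^{j}-1$ is invertible for $j \neq 0$, we have $b_{1}(M_{n})=1$, and $Y=Y_{n}$ is a rational homology sphere. By Thurston's Dehn surgery theorem $Y$ is hyperbolic for large $n$, and a given essential loop in $\Mi$ is essential in $Y$ for large $n$.

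\para We write $\|\cdot\|$ for the Thurston norm and $|\cdot|$ for the $\ell^{1}$-norm of a real chain or cochain. By \cite[Corollary 6.18]{Gab1}, $2\|\xi\|$ is the infimum of $|z|$ over the singular relative cycles $z$ dual to $\xi$. The letter $C$ denotes constants which do not depend on $n$.

\para Triangulate $M$ with $F$ as a subcomplex. Since $\Delta(\al)=0$, the second homology of $M$ with coefficients twisted by $\al$ is non-zero. Taking real parts of multiples of a twisted cycle gives locally finite simplicial $2$-cycles $\Theta(\zeta)$ in $\Mi$, depending $\R$-linearly on $\zeta \in \C$, with
$$
\tau^{-1}\Theta(\zeta)=\Theta(\al\zeta).
$$
The dual class $x_{\zeta} \in H^{1}(\Mi;\R)$ is non-zero for $\zeta \neq 0$. Let $\Theta_{[i,j)}(\zeta)$ be the part in levels $i,\ldots,j-1$, and put $d(\zeta)=\partial\Theta_{[0,\infty)}(\zeta)$. This is a $1$-cycle on $F_{0}$, dual there to $x_{\zeta}$ up to sign. In $M_{n}$ we have
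$$
\partial\Theta_{[0,n)}(\zeta)=d\big((1-\al^{n})\zeta\big).
$$

\noindent Let $N$ be the longitudinal filling of $M$, with the triangulation extended over it. It is irreducible, by \cite{Gab3} in the case of $S^{3}$, and its infinite cyclic cover has $H_{1}(N_{\infty};\Q)=H$. We will need to know that the classes on $N_{\infty}$ are expensive to represent.

\begin{lemma}\label{lem:cost}
$H$ is spanned by loops $\ga$ with the following property. There is a constant $C$ such that
$$
\Big|\sum_{j} t_{j}\,(z \cdot \tau^{j}\ga)\Big| \leq C\big(|z|+|\partial z|\big)
$$
for every finite sequence with $|t_{j}| \leq 1$ and every singular $2$-chain $z$ in $N_{\infty}$ with simplicial boundary.
\end{lemma}

\pf The group of $N$ is not virtually solvable, for otherwise $N$ would be a torus bundle and $\al$ a root of unity. Consider the JSJ decomposition of $N$. We take the loops which lie in a lift of a hyperbolic piece, together with the closed regular fibers in the lifts of Seifert pieces with hyperbolic base. Those which vanish in $H$ are omitted.

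\step{I} The inequality. Let $\ga$ lie over the piece $Q$. Give $Q$, or its base, a complete hyperbolic metric of finite volume. Choose a compactly supported closed $2$-form dual to $\ga$, pulled back from the base in the Seifert case, and let $\omega$ be the sum of its translates with coefficients $t_{j}$. This form is uniformly bounded.

Lift a singular triangle to the universal cover of $N$, and consider a copy of the universal cover of $Q$. Send a vertex in this copy to its image in $\mathbb{H}^{3}$ or $\mathbb{H}^{2}$, and any other vertex to the cusp point of the boundary plane facing it. Integrate $\omega$ over the resulting geodesic triangle, and sum over the copies. The copies are vertices of a tree, so at most one of the triangles is non-degenerate; compare \cite{BBF}. We obtain a uniformly bounded cocycle. It differs from intersection with $\sum t_{j}\tau^{j}\ga$ by the coboundary of a cochain which is uniformly bounded on the edges of the triangulation. This gives the inequality.

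\step{II} The span $H'$ of these loops is $H$. A JSJ torus lifts to annuli or to tori. The core of such an annulus is periodic under $\tau$, so it vanishes in $H$. The homology of a lifted torus lies in $H'$. This is clear if it adjoins a hyperbolic piece. Otherwise each side supplies a fiber slope in $H'$, and the two slopes differ. (For the twisted $I$-bundle over the Klein bottle use the rational longitude, which is a fiber.)

By Mayer--Vietoris, $H/H'$ is now an extension of the homology of the dual graph by the direct sum of the homologies of the lifted Seifert pieces, modulo boundary and closed fibers. We claim that a power of $\tau$ acts trivially on each of these two terms. The first is a finite dimensional submodule of a permutation module. On a lifted piece whose fibers are not closed, a power of $\tau$ is isotopic to the identity. If the fibers are closed and there are infinitely many lifts, their summands vanish since $H$ is finite dimensional. If there are finitely many lifts, their bases are infinite cyclic covers of a compact surface and must be planar for the same reason, so only the curve separating the two ends remains. This proves the claim, and hence $H/H'=0$. $\Diamond$

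\section{Improving a thick surface to a foliation}

\noindent In this section $Y$ is any hyperbolic rational homology sphere. A {\em box} is an embedded $P \times [0,1]$, where $P$ has genus two and one boundary circle, which contains an essential loop of $Y$. The last coordinate is called vertical. A {\em band} is a cube attached to the side of a box along two opposite vertical faces, respecting the upward direction. A {\em block} $Z$ is a union of finitely many boxes and bands which are disjoint except for these attachments. Its boundary consists of the tops and bottoms of the boxes and bands, and a vertical remainder, the {\em wall}.

\begin{defn}
Let $S$ be a properly embedded, co-oriented surface in the exterior of a link $c$. We say that $Z$ is a block of {\em thickness} $m$ for $S$ if the following hold.
\ben
\item The neighborhood $\nu(c)$ lies in the interior of $Z$.
\item The tops and bottoms lie in $S$, and $S$ meets the wall in curves transverse to the vertical lines. All of these are co-oriented upward.
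\item Each box and band has a collar of its top, its {\em margin}, which misses $\nu(c)$ and meets $S$ in $m+1$ horizontal sheets co-oriented upward. No band is attached to the margin of a box.
\een
\end{defn}

\begin{prop}\label{prop:block}
Suppose that $Y$ has no co-oriented taut foliation. Let $Z$ be a block of thickness $m$ for $S$, meeting every sphere component of $S$. Let $D$ be the number of planar components of the part of $S$ which lies in $Z$ below the margins. Then
$$
\|[S]\| \leq -\chi(S)-m+2D.
$$
\end{prop}

\pf We use induction on $m$. A component of $S$ which misses $Z$ is closed, so it is null-homologous and can be discarded. Every sphere or disc component contains one of the $D$ planar pieces, and the case $m=0$ follows.

\step{I} Let $W$ be the exterior of $Z$, cut along $S$. It is a sutured manifold whose annular sutures are the strips into which $S$ divides the wall. One of $R_{\pm}$ consists of the upper side of $S \setminus Z$ and the tops, and the other of the lower side and the bottoms. Hence $\chi(R_{+})=\chi(R_{-})$. A closed component of $R_{\pm}$ contains a copy of $P$, so it is not a torus. Every component of $S \cup Z$ contains a box and therefore lies in no ball, so $W$ is irreducible.

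Consequently, either $W$ is taut or it contains a surface $R'$ without sphere components, homologous to $R_{\pm}$ and bounded by the cores of the sutures, with $\chi(R')>\chi(R_{\pm})$.

\step{II} Suppose $W$ is taut. By \cite[Theorem 4.2]{Gab1} it has a co-oriented Reebless foliation, tangent to $R_{\pm}$ and transverse to the sutures, with no two dimensional Reeb component in a suture. Gluing along $S$, we obtain a foliation of the exterior of $Z$ which is tangent to the tops and bottoms and transverse to the vertical lines of the wall.

The two sides of a band are rectangles foliated as products, so the foliation extends over the band as a product. The side $\partial P \times [0,1]$ of each box is now foliated, with some holonomy. Every increasing homeomorphism of an interval is a commutator; see \cite[section 3]{TaoL}. So the foliation extends over the box as a flat bundle.

A leaf which meets $S \cup Z$ enters a box, and there it covers $P$. It cannot be a torus. If a Reeb component met a box it would therefore contain it, and the top of that box would lie in a plane. So any Reeb component lies inside $W$, where there are none. A Reebless foliation of an atoroidal manifold has no torus leaf, and is taut. This contradicts our assumption.

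\step{III} So $R'$ exists. Push $S$ slightly in the direction of its co-orientation. The tops leave $Z$, and the part of $S$ outside $Z$ becomes a parallel copy of $R_{+}$ or $R_{-}$. Replace it by $R'$. This preserves the homology class and increases $\chi(S)$. Lower the top of each box and band to its highest remaining sheet, and raise the bottom to its lowest sheet. We obtain a block of thickness $m-1$ with the same $D$, and the induction applies. $\Diamond$

\section{Surfaces of least energy}

\noindent Call a framed, oriented link $c \subset \Mi$ {\em shielded} if no component is null-homotopic or peripheral and, when $K$ is fibered, the following also holds. In each direction there are two components, separated from all the others by a fiber, whose projections to $F$ are not powers of simple curves and together fill $F$.

\para Enumerate the shielded links up to isotopy. A {\em state} consists of $\zeta \in \C$ with $|\zeta|=1$, one of the first $r$ links $c=\bigcup c_{i}$, and real weights $b_{i}$ with $|b_{i}| \leq r/n$, such that
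$$
\sum b_{i}[c_{i}]=\big[d\big((1-\al^{n})\zeta\big)\big] \in H \otimes \R.
$$
We write $\Gamma$ for constants which depend on $r$ but not on $n$, and we let $r=r(n)$ tend to infinity so slowly that each $\Gamma$ below is $n^{o(1)}$. The constants $C$ in this section depend on neither $r$ nor $n$. For large $n$ there are states, since some shielded link spans $H$.

\para Let $X=Y \setminus \nu(c)$. As $Y$ is a rational homology sphere, there is a unique $\xi \in H^{1}(X;\R)$ with value $b_{i}$ on the meridian of $c_{i}$. It is dual to $\Theta_{[0,n)}(\zeta)$, corrected near $c$ by a chain of norm at most $\Gamma/n$. Away from $c$ it agrees with $x_{\zeta}$, and $\|\xi\| \leq Cn$. If $\lambda_{i}$ are the framing curves, the {\em energy} of the state is
$$
\En=\|\xi\|-\sum|\xi(\lambda_{i})|.
$$
The states form a compact set, so for each $n$ some state has least energy. When we need a surface we will perturb the weights to rational numbers, by an amount too small to affect any estimate.

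\para The shields prevent a surface from being pulled out of shape over a long distance. Put $X^{\circ}=M_{n} \setminus \nu(c)$, and fix a spine of $F$.

\begin{lemma}\label{lem:cross}
For each shielded $c$ there are $\rho$ and $\Gamma$, independent of $n$, such that $c \subset M[-\rho,\rho]$ and every essential surface $S \subset X^{\circ}$ can be isotoped to meet the spines of $F_{\pm\rho}$ in at most $\Gamma|\chi(S)|$ points.
\end{lemma}

\pf We regard a range of levels, with $\nu(c)$ removed, as a pared manifold whose parabolic locus lies on $\partial \Mi$ and $\partial\nu(c)$. We first find such a manifold in which $F_{\rho}$ can be isotoped off the characteristic submanifold.

If $K$ is not fibered then $F$ is quasi-Fuchsian, \cite{Fenl}. So, outside the cusp, the geodesics homotopic into $F_{k}$ stay a bounded distance from it. Hence no essential annulus or rectangle joins $F_{k}$ to $F_{l}$ once $|k-l|$ is large. We take a long range of levels beyond $c$, with $F_{\rho}$ in the middle.

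If $K$ is fibered we take $M[-\rho,\rho] \setminus \nu(c)$. An essential annulus or rectangle starting on $F_{\rho}$ cannot reach the fiber behind the last two components, because these fill $F$. If it stops short of that fiber, then it is an annulus which encloses one of the two components or ends on it. That component would be a power of a simple curve. So there is no such annulus or rectangle.

In both cases Thurston's theorem puts $F_{\rho}$ inside a piece $Q$, independent of $n$, which is hyperbolic with geodesic boundary. Remove the inessential intersections of $S$ with the frontier of $Q$, and push all boundary compressions out of $Q$. Then $S \cap Q$ is essential and is no more complicated than $S$. Double $Q$ along its geodesic boundary. Truncate the cusps and flatten the metric near them, keeping it non-positively curved and keeping it hyperbolic near the spine. The double of $S \cap Q$ has an invariant least area representative, embedded except that parallel sheets may coincide, \cite{FHS}, \cite{Hass}. By Gauss--Bonnet its area in the hyperbolic region is at most $4\pi|\chi(S)|$. Averaging over small displacements of the spine gives the bound. The same argument applies to $F_{-\rho}$. $\Diamond$

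\para Decompose $M$ into its truncated Epstein--Penner polyhedra, with $F$ normal, and assign each polyhedron of $\Mi$ equivariantly to a level which it meets. We recall the combinatorial area of \cite{Lack}, \cite{Fute}. A disc in a polyhedron has area equal to the sum of the exterior dihedral angles at its corners, plus $\pi$ for each side on $\partial M$, minus $2\pi$. The areas of the discs in a surface add up to $-2\pi\chi$. There are finitely many types of normal disc in a polyhedron. Their areas are positive, except for the vertex links and the boundary bigons, which have area zero.

\begin{prop}\label{prop:dense}
Let $L=n^{2/3}$. For any state, and any $A$ with $A\xi$ integral, there is a norm-minimizing surface $S \subset X$ dual to $A\xi$ which is normal in $M[2L,3L]$ and has at most $CLA$ discs there.
\end{prop}

\pf We choose $S$, bound its total size crudely, and then show that it cannot concentrate near $c$.

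\step{I} Consider the surfaces $S^{\circ} \subset X^{\circ}$ dual to $A\xi$ whose boundary on $\partial M_{n}$ is essential. These boundary curves sum to zero. If they are meridians, let $p$ be their number and cap them off. Otherwise put $p=0$ and join them in pairs by annuli. We require the resulting surface $S \subset X$ to be norm-minimizing, with $p$ as small as possible. Then $S^{\circ}$ can be taken essential, and
$$
-\chi(S^{\circ})=A\|\xi\|+p.
$$
If an annulus in the complement of $S^{\circ}$ joins a curve on $S^{\circ}$ to a longitude of $\partial M_{n}$, we may surger along it without losing these properties. We call this {\em cutting a tube}.

Apply Lemma \ref{lem:cross}, and cut tubes to remove the peripheral circles of $S^{\circ} \cap F_{\pm\rho}$. We can then arrange that $S^{\circ} \cap F_{\pm\rho}$ meets the faces of the polyhedra in at most $\Gamma|\chi(S^{\circ})|$ points. Subject to this bound, minimize the number of points on the ideal edges in $M[\rho,n-\rho]$, and then the number on the boundary edges. As $F$ is normal, the usual normalization moves can be made without crossing $F_{\pm\rho}$. So each piece of $S^{\circ}$ in a polyhedron of $M[\rho,n-\rho]$ is a normal disc, unless it meets $F_{\pm\rho}$.

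\step{II} Let $a_{j}$ be the area of the normal discs in level $j$. Away from $F_{\pm\rho}$, the number of discs in level $j$ is at most $C\sum_{|i-j| \leq C}a_{i}$. This is clear for the discs of positive area. Following bigons around an ideal edge leads to a disc of positive area, for otherwise they close up into a compressible annulus.

For the vertex links, consider an essential annulus of bounded width in $\partial M_{n}$ near level $j$. If every ideal vertex there had a link in $S^{\circ}$, the innermost links would form a boundary-parallel annulus, and cutting this tube would remove a point from an ideal edge. So some vertex has no link. The numbers of links at adjacent vertices differ by at most the number of other discs nearby, and the bound follows.

\step{III} Every piece has area at least $-2\pi$, and the part of $S^{\circ}$ in $M[-\rho,\rho]$ has Euler characteristic at most the number of its curves on $F_{\pm\rho}$. Hence
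$$
\sum a_{j} \leq \Gamma|\chi(S^{\circ})| \leq \Gamma(nA+p).
$$
Each meridian in $\partial S^{\circ}$ passes through every level, so $np \leq C\sum a_{j}$. Therefore $p \leq \Gamma A$ and $\sum a_{j} \leq \Gamma nA$. It follows that any $L$ consecutive levels away from $c$ include a {\em light} level, within a bounded distance of which there are at most $\Gamma nA/L=o(LA)$ discs.

Choose light levels $k_{1} \in [L/2,3L/2]$, $k_{2} \in [4L,5L]$ and $k_{3} \in [n-2L,n-L]$. For a set of levels $I$ write $a(I)=\sum_{j \in I}a_{j}/2\pi A$. Cutting $S^{\circ}$ at $k_{1}$ and $k_{3}$ gives
\begin{equation}\label{eq:low}
\|\xi\| \geq a([k_{1},k_{3}])-o(L).
\end{equation}

\step{IV} Let $q$ be as in (\ref{eq:dio}). Obtain $I$ from $[k_{2},k_{3}]$ by deleting an interval which contains the levels within $L$ of $-q$, has light ends, and has length at most $4L$. On $I$, represent $S^{\circ}/A$ by a singular chain relative to $\partial M_{n}$, of norm at most $2a(I)+o(L)$, whose boundary at the ends of $I$ is simplicial of norm $o(L)$. On the other levels take $\Theta=\Theta_{[0,n)}(\zeta)$. At each end of $I$ the two boundaries are dual to the same class on the Seifert surface, so a chain of norm $o(L)$ joins them. The result is a chain $z$ with
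$$
|z| \leq 2a(I)+CL.
$$
The difference $z-\Theta$ is a relative cycle supported on $I$, so it is homologous to a multiple of $F$. We have no control over this multiple, but we can cancel it. Put
$$
z^{*}=\tfrac{1}{2}(z-\tau^{q}z)+\tfrac{1}{2}(\Theta+\tau^{q}\Theta)
=\Theta+\tfrac{1}{2}(1-\tau^{q})(z-\Theta).
$$
By (\ref{eq:dio}) we have $|\Theta+\tau^{q}\Theta| \leq C$, so $|z^{*}| \leq |z|+C$. Both $I$ and $I+q$ avoid $c$. Thus $z^{*}$ equals $\Theta$ near $c$, and a correction of norm at most $\Gamma$ turns it into a relative cycle in $X^{\circ}$ dual to $\xi$. Filling in the solid torus does not increase the norm of $\xi$, so
$$
\|\xi\| \leq a(I)+CL.
$$
With (\ref{eq:low}) this gives $a([k_{1},k_{2}]) \leq CL$, and step II finishes the proof. $\Diamond$

\section{The limiting lamination}

\noindent Take a state and a surface $S$ from Proposition \ref{prop:dense} for each $n$ in an infinite sequence, with $A \to \infty$. We now look for blocks in $S$.

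\begin{prop}\label{prop:find}
There are a shielded link $c'=c'_{0} \cup c'_{1}$ and a block $Z \supset c'$ in $\Mi$, and, along a subsequence, levels $k \in [2L,3L]$, with the following properties. Here $Z$ and $c'$ are moved to level $k$ by $\tau^{k}$ and a small isotopy.
\ben
\item $S \cap Z$ consists of evenly spaced horizontal sheets, co-oriented upward. In each box and band their number is asymptotic to a positive multiple of $A$.
\item Each component of $c'$ runs between the sheets, except along at most one vertical segment. Each component of $c'_{1}$ lies alone in a box without bands.
\item The real span of the components of $c'_{0}$ contains $[d(\zeta)]$ for every $\zeta \in \C$.
\item In each box, $c'_{0}$ lies over a half-disc at the boundary of $P$. The loops in the rest of the box vanish in $H_{1}(\Mi \setminus c'_{0};\Q)$.
\een
\end{prop}

\pf We first form the limit, then study its leaves, and finally return to $S$.

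\step{I} Choose $k$ at random in $[2L,3L]$ and translate $S$ by $\tau^{-k}$. For each type of normal disc, give each of its copies in $S$ thickness $1/A$. Record the length of the resulting interval, and the function on it which gives the co-orientations $\pm 1$. Record the phase $\al^{k}\zeta$ as well. We use the weak topology on the functions. By Proposition \ref{prop:dense} the expected lengths are bounded. So, along a subsequence, the distribution of these data converges to a $\tau$-invariant probability measure for which the expected lengths are finite.

Almost every point of the limit consists of a phase, which we again call $\zeta$, and an interval of discs of each type. The intervals are glued across the faces by isometries and form a measured lamination in $\Mi$. There is also a function $\sigma$ with values in $[-1,1]$, the limit of the signs. It is constant on leaves up to co-orientation, and the lamination weighted by $\sigma$ is dual to $x_{\zeta}$. We ignore sets of leaves of measure zero. Then every compact part of a leaf has a product neighborhood foliated by parallel copies.

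Put $G=2\dim H+2$. Call a leaf {\em large} if $\sigma \neq 0$ on it and it contains a compact subsurface of genus $G$.

\step{II} The class $u$ carried by the other leaves is almost surely zero. By Poincar\'e recurrence, $u$ is a recurrent vector for $\tau$, so it is a sum of eigenvectors whose eigenvalues have modulus one. Suppose $u \neq 0$, and take a loop $\ga \subset \Mi$ from Lemma \ref{lem:cost} with $u(\ga) \neq 0$. The numbers $u(\tau^{j}\ga)$ are bounded, and the sum of their squares over $0 \leq j<l$ grows linearly in $l$.

Choose a large $l$ for which the mass near $F_{l}$ is $o(l)$. The discs in $M[0,l]$ are parametrized by finitely many intervals, and the gluing isometries generate a virtually abelian group. The leaf relation is therefore hyperfinite, \cite{CFW}. That is, after cutting along a set of normal arcs of measure at most $1$, every leaf in $M[0,l]$ becomes compact.

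Consider the resulting pieces of the leaves which have $\sigma \neq 0$ and are not large. In $N_{\infty}$, cap off those of their boundary circles which lie in $\partial\Mi$. A piece which becomes closed meets every loop algebraically zero times, and we omit it. Any other piece has genus less than $G$, and has some number $e \geq 1$ of sides along the cuts or at the ends of $M[0,l]$. So it is a sum of at most $Ce$ singular triangles. Integrate these sums against $\sigma$. The sides along the cuts cancel. The sides in $\partial\Mi$ can be coned off, since the preimage of the filling solid torus is contractible.

We obtain a chain $z$ with simplicial boundary and $|z|+|\partial z|=o(l)$. For $C \leq j \leq l-C$ it satisfies $z \cdot \tau^{j}\ga=u(\tau^{j}\ga)$, up to an arbitrarily small error from passing to a finite sum. This contradicts Lemma \ref{lem:cost}, with $t_{j}$ proportional to $u(\tau^{j}\ga)$.

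\step{III} For an interval $J$ of parallel discs, let $U(J) \subset H$ be spanned by the loops which follow a leaf from $J$ to $J$ and close up along $J$. As $J$ shrinks to a point $s$, this space stabilizes to a space $U(s)$, which is constant along leaves. Let $U$ be the smallest subspace containing $U(s)$ for almost every $s$ on a large leaf. There are only countably many subspaces of $H$, and the distribution of $U$ is $\tau$-invariant. So almost surely a power of $\tau$ preserves $U$.

Call a non-compact boundary component of a leaf a {\em line}. Almost every line is proper, since it belongs to a measured lamination of an annulus. Almost every line also passes through every level: if lines with a first or last level had positive measure, invariance would make the expected length of lines in each level infinite. Thus the lines form a space of finite measure. A path with ends on $\partial\Mi$ has a class in $H$, because the longitude is null-homologous.

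We claim that a path joining two lines in a large leaf has its class in $U$. List the intervals $J$ with rational endpoints and $U(J) \subset U$, and assign to each large leaf the first one which it meets. Join $J$ to $\partial\Mi$ by a fixed path, and to a line by a path in the leaf. This labels the lines measurably by elements of $H/U$, and the class of a path joining two lines is the difference of their labels.

If the claim fails, there are a combinatorial type of path, with class $\ga$, and a number $\delta>0$, such that the following has positive probability: $\ga \notin U$, and a set of such paths of measure at least $\delta$ joins lines which cross the levels concerned at most $1/\delta$ times. By recurrence, this also happens for infinitely many translates $\tau^{j}\ga$. Outside a set of lines of arbitrarily small measure, the labels lie in a finite set. So infinitely many of the $\tau^{j}\ga$ have the same non-zero image in $H/U$. Then $\tau^{i}-1$ has a kernel on $H/U$ for some $i \neq 0$ with $\tau^{i}U=U$, which is impossible.

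\step{IV} Next, $U \otimes \R$ contains $[d(\zeta')]$ for every $\zeta' \in \C$. Let $w$ be a closed $1$-form which vanishes near $\partial\Mi$ and annihilates $U$. Collapse each interval of discs to a single disc. Define a function $f$ on each large leaf by integrating $w$ from a line if the leaf has one, and from its assigned interval otherwise. By step III, $f$ is well defined. It is measurable, constant on each boundary component, and zero on the lines.

Truncate $f$ at $\pm t$, and integrate its differential over the curves in which the large leaves meet $F_{0}$, weighted by $\sigma$. The result is zero. Indeed the interior terms cancel because the measure is invariant, the lines contribute nothing, and a boundary circle meets $F_{0}$ algebraically zero times. Letting $t \to \infty$ shows that $w$ has integral zero over these curves. By step II this integral is $\pm w(d(\zeta))$. Hence $[d(\zeta)] \in U \otimes \R$. If $\tau^{i}U=U$ with $i \neq 0$, the same holds for $[d(\al^{i}\zeta)]$. Since $\al^{i}$ is not real, the assertion follows.

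\step{V} Fix a point in the support of the limit measure at which all of this holds, and choose levels $k$ at which the data of $S$ converge to it. Take finitely many points $s$, on distinct large leaves, whose spaces $U(s)$ span $U$.

A homomorphism from the homology of a surface to $\Q$ vanishes on a subsurface of genus one less. So each of these leaves contains a subsurface $P_{s}$, of genus $\dim H+2$ and with one boundary circle, whose loops vanish in $H$. Thicken these to disjoint products $P_{s} \times J_{s}$. We may take $\int_{J_{s}}\sigma \neq 0$.

A path in a leaf can be diverted around any of the products which it crosses, without changing its class. The homology of a surface relative to boundary circles is generated by embedded arcs. So $U$ has a basis of loops, each formed from an embedded arc in a leaf, outside the products, with both ends on the same $\partial P_{s} \times J_{s}$. Slide the ends along $\partial P_{s}$ until they lie over a short arc, and displace the arcs to distinct leaves. Thin neighborhoods of the arcs are our bands. Let $c'_{0}$ consist of their cores, each closed up inside its product, near the short arc, using at most one vertical segment.

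The link $c'_{0}$ has at most $\dim H$ components. So $P_{s}$ contains a subsurface $P$ of genus two, adjoining the short arc, whose loops have linking number zero with all of them. The products $P \times J_{s}$ are our boxes. Properties (3) and (4) hold.

\step{VI} We transfer this picture to $S$. A sheet of $S$ followed around a loop of $P_{s}$ returns displaced by some number $h=o(A)$ of sheets. The loop vanishes in $H$, so the signs of these $h$ sheets sum to zero. This is true wherever we start in $J_{s}$. If $h \neq 0$, the sum of the signs over $J_{s}$ would be $o(A)$, contrary to $\int_{J_{s}}\sigma \neq 0$. So the sheets close up to parallel copies of $P_{s}$. If two adjacent copies had opposite co-orientations, replacing them by the annulus between their boundaries would simplify $S$. Hence they are all co-oriented alike. The sheets in a band continue those in its box, and (1) follows.

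It remains to supply shields when $K$ is fibered. The component of $S$ containing $P$ is incompressible. A null-homotopy in $\Mi$ would miss $c$ for large $n$, so $\pi_{1}(P)$ has non-abelian image in $\pi_{1}(\Mi)$. In particular each box contains a loop which is essential in $Y$, whether or not $K$ is fibered. In the fibered case $P$ contains a curve $g$ which is not a power of a simple curve on $F$. By recurrence, translates of $P$ occur in large leaves at arbitrarily distant levels in both directions. Two sufficiently distant translates of $g$ fill $F$, since the monodromy is pseudo-Anosov. Choose two such boxes far out in each direction, and put a knot homotopic to the translate of $g$ between two sheets of each. These knots form $c'_{1}$. If $K$ is not fibered, $c'_{1}$ is empty. $\Diamond$

\section{Moving the boundary}

\noindent {\bf Proof of Theorem \ref{thm:fol}:} If a root of $\Delta$ is a root of unity, infinitely many $Y_{n}$ are irreducible with $b_{1}>0$, and these have taut foliations by \cite{Gab1}. Otherwise, suppose that $Y=Y_{n}$ has no co-oriented taut foliation for infinitely many denominators $n$. For each of them take a state of least energy $\En$, with link $c$, class $\xi$ and surface $S$, and apply Proposition \ref{prop:find}. We will find a state of smaller energy.

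\step{I} By (3) and (\ref{eq:dio}), there are weights of size $O(1/n)$ on $c'_{0}$ which, with zero weights on $c'_{1}$, make $c'$ into a state with phase $\al^{k}\zeta$ for all large $n$. Translate it to level $k$, and call its class $\xi'$ and its energy $\En'$. On the exterior of $c \cup c'$, the difference $\xi'-\xi$ is dual to
$$
\Theta_{[0,k)}\big((\al^{n}-1)\zeta\big),
$$
corrected near $c$ and $c'$. This chain has norm at most $\Gamma L/n=o(1)$. So $\xi'-\xi$ is represented by a cocycle $v$ with $|v|=o(1)$, on a triangulation which is periodic away from the two links.

We choose this triangulation so that $Z \setminus \nu(c')$ is a subcomplex of fixed combinatorial type, obtained by subdividing vertical prisms. Then $S \cap Z \setminus \nu(c')$ is the normal surface dual to an integral cocycle $v_{S}$. There is $\eta>0$ such that the following can also be arranged. Every triangle in the wall has a vertical edge crossing at least $\eta A$ sheets. Every box and band has collars of its top and bottom which are subcomplexes, miss $\nu(c')$, and contain more than $\eta A$ sheets; in a box they also miss the bands.

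By (4), $v$ is exact on these collars and on the boxes containing $c'_{1}$. We may assume that it vanishes there. Replacing $S$ by parallel copies, we may also assume that $Av$ is integral. The normal surface $y$ dual to $Av$ has $o(A)$ cells.

\step{II} Inside $Z$, let $T$ be the normal surface dual to $v_{S}+Av$. The Euler characteristic of a dual surface is a Lipschitz function of the cocycle. Each component $c'_{i}$ meets $S$ with a single sign, by (2). Therefore
$$
-\chi(T) \leq -\chi(S \cap Z)+A\sum|\xi(c'_{i})|+o(A).
$$
The surface $T$ agrees with $S$ in the collars, and it is transverse to the vertical lines of the wall.

Each normal disc of $S$ below the top collars is joined to the handles of a box by a path of bounded length in its sheet. The same path can be followed from a disc of $T$, unless it passes within $o(A)$ sheets of a vertex. By (4), the sheets of $T$ close up over the handles, with the same exception. So only $o(A)$ components of $T$ below the top collars are planar.

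\step{III} Outside $Z$, we add $y$ to $S$. First make their boundaries on $\partial\nu(c)$ essential and in minimal position. If a circle of intersection bounds a disc in one of the surfaces, surger the other along an innermost such disc and discard any sphere which appears. This does not increase $-\chi$. When no such circles remain, the oriented sum has no sphere components, and its Euler characteristic is the sum of the two.

On the wall, the boundary of this sum differs from $\partial T$ by $o(A)$ pairs of oppositely signed points on edges. Cancel these by tubing, compress the trivial circles which arise, and discard any spheres. This changes $\chi$ by $o(A)$. Now glue to $T$.

The resulting surface is dual to $A\xi'$, which vanishes on the meridians of $c$. On each component of $\partial\nu(c)$, join oppositely oriented boundary curves by annuli. There remain $A|\xi'(\lambda_{i})|=A|\xi(\lambda_{i})|+o(A)$ coherently oriented meridians, and we cap them off. No sphere is created, since closed surfaces in $Y$ separate. We have a surface $S'$ in $Y \setminus \nu(c')$, dual to $A\xi'$, whose sphere components all meet $Z$, with
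$$
-\chi(S') \leq A\|\xi\|-A\sum|\xi(\lambda_{i})|+A\sum|\xi(c'_{i})|+o(A)
=A\En+A\sum|\xi'(\lambda'_{i})|+o(A).
$$
Here $\lambda'_{i}$ are the framing curves of $c'$.

\step{IV} By step II, $Z$ is a block of thickness at least $\eta A-1$ for $S'$, with $D=o(A)$. Proposition \ref{prop:block} gives
$$
\En'=\|\xi'\|-\sum|\xi'(\lambda'_{i})| \leq \En-\eta+o(1).
$$
For large $n$ this contradicts the choice of $\En$. $\Diamond$

\para {\bf Proof of Theorem \ref{thm:main}:} If a root of $\Delta$ is a root of unity, then $b_{1}(Y_{n})>0$ for infinitely many $n$. Otherwise choose a prime summand of $K$ whose Alexander polynomial has a root on the unit circle. Its branched covers are connected summands of the $Y_{n}$, and a summand of an $L$-space is an $L$-space. So we may assume that $K$ is prime. It is not a torus knot, since the roots of $\Delta$ are not roots of unity. If it is a satellite knot, then no $Y_{n}$ with $n \geq 2$ is an $L$-space, by \cite{BGH}. If it is hyperbolic, we apply Theorem \ref{thm:fol}. $\Diamond$

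\section{Examples}

\noindent {\bf Example 1:} Let $D_{1},\ldots,D_{4}$ be the positive Dehn twists along a chain of four curves in a genus two surface with one boundary circle. The monodromy $D_{1}D_{2}^{-1}D_{3}D_{4}^{-1}$ is alternating, so all of its powers give $L$-spaces. Changing one sign gives $D_{1}D_{2}D_{3}D_{4}^{-1}$, whose binding is the knot $6_{2}$ up to mirror image, with
$$
\Delta(t)=t^{4}-3t^{3}+3t^{2}-3t+1.
$$
This polynomial is irreducible and not cyclotomic, and it has a pair of roots on the unit circle with $t+t^{-1}=(3-\sqrt{5})/2$. So infinitely many $Y_{n}$ have taut foliations. Neither $6_{2}$ nor its mirror is strongly quasipositive, and its fractional Dehn twist coefficient is zero by \cite{BNS}. Thus \cite{BBG}, \cite{Hedd} and \cite{BoHu} do not apply.

\para {\bf Example 2:} Beyond the pseudo-Anosov condition, the hypothesis of Theorem \ref{thm:fol} depends only on the action on homology. The conclusion of Example 1 therefore persists, along the same sequence of $n$, after composing the monodromy with any element of the Torelli group which leaves it pseudo-Anosov.

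\para {\bf Example 3:} A knot whose determinant is $3$ modulo $4$ has non-zero signature, so $\Delta$ has a root on the unit circle. Every such knot has infinitely many cyclic branched covers which are not $L$-spaces. This includes all the alternating ones, although their double branched covers are $L$-spaces.

\end{document}
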